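\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\chr}{\mathbf{1}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\opH}{\mathcal{H}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

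\begin{document}

\title[Grushin operators with measurable coefficients]{Optimal multiplier theorems for Grushin operators with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dall'Ara and Martini proved a Mihlin--H\"ormander theorem, with an $L^2$ Sobolev condition of optimal order, for the operators $-\partial_x^2-V(x)\partial_y^2$ whose coefficient is a doubling single-well potential of class $C^{1,\theta}$. We prove it for every doubling weight $V$, and extend it to all dimensions, with threshold equal to half the topological dimension. A matrix version covers the model filiform groups of every step. We also treat arbitrary coefficients $V\geq0$. For these the $L^p$ bounds, $1<p<\infty$, hold with the same threshold under an $L^\infty$ Sobolev condition. The $L^1$ bounds do not, and in the plane their optimal threshold is $3/2$.
\end{abstract}

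\maketitle

\section{Introduction}

\subsection{Statement of the results}
This paper concerns spectral multipliers of the Grushin operators
\begin{equation}\label{eq:grushin}
\opL=-\Delta_x-\sum_{j,k=1}^{n_2}V_{jk}(x)\,\partial_{y_j}\partial_{y_k}
\end{equation}
on $\RR^{n_1}_x\times\RR^{n_2}_y$, where $V$ is a locally integrable function with values in the real symmetric positive semidefinite matrices. The basic case is that of a scalar coefficient, $\opL=-\Delta_x-V(x)\Delta_y$. We put $d=n_1+n_2$ and $V_\xi(x)=V(x)\xi\cdot\xi$.

For $n_1=n_2=1$, Dall'Ara and Martini \cite{DM1,DM2} obtained an optimal multiplier theorem, assuming that $V(-x)\simeq V(x)\simeq xV'(x)$ and that $V'$ satisfies a scale-invariant H\"older condition. Our first result uses only the size of the averages of $V$.

\begin{dfn}
For a nonnegative $W\in L^1_{\mathrm{loc}}(\RR^{n_1})$, let $\rho_W(x,r)=r^{2-n_1}\int_{B(x,r)}W$. For $\kappa\geq1$, the class $\DD(\kappa)$ consists of the nonzero $W$ such that
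\[
\kappa^{-1}t^{1/\kappa}\rho_W(x,r)\leq\rho_W(x,tr)\leq\kappa t^{\kappa}\rho_W(x,r)\qquad(x\in\RR^{n_1},\ r>0,\ t\geq1).
\]
\end{dfn}

Conditions of this form were used by Shen \cite{Sh}. If $n_1\leq2$, then $W$ lies in some $\DD(\kappa)$ exactly when $W\,dx$ is a doubling measure. Examples in any dimension are the radial nondecreasing doubling functions, the powers $|P|^a$ of a nonzero polynomial with $a>0$ (here $\kappa$ depends only on $a$, $n_1$ and $\deg P$), and all measurable functions comparable to these.

\begin{thm}\label{thm:main}
Assume that $V_\xi\in\DD(\kappa)$ for all $\xi\neq0$, and that either $V$ is diagonal (for instance, scalar) or $n_1=1$. Let $s>d/2$.
\begin{enumerate}[label=(\roman*)]
\item\label{en:l1} If $\supp\mm\subseteq[-1,1]$, then
\[
\sup_{t>0}\|\mm(t\opL)\|_{L^1\to L^1}\lesssim_s\|\mm\|_{L^2_s}.
\]
\item\label{en:mh} If $0\neq\eta\in C^\infty_c((0,\infty))$ and $1<p<\infty$, then, for every $\mm$,
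\[
\|\mm(\opL)\|_{L^1\to L^{1,\infty}}+\|\mm(\opL)\|_{L^p\to L^p}\lesssim_{s,p}\sup_{t>0}\|\mm(t\cdot)\eta\|_{L^2_s}.
\]
\end{enumerate}
\end{thm}

In the plane this is \cite[Theorem 1.1]{DM2} with no continuity, monotonicity or single-well assumption. In higher dimensions the threshold $d/2$ was known for $V(x)=|x|^2$ \cite{MS,MM} and, under restrictions on $n_2/n_1$, for certain sums of power-like functions of one variable \cite{CS,DM0}. For measurable coefficients comparable to power laws, the theorem of Robinson and Sikora \cite{RS} requires an $L^\infty$ condition whose order grows with the degree. It is asked in \cite[Section 1.1]{DM1} whether $d/2$ is the threshold for all of those operators, and Theorem \ref{thm:main} shows that it is. By transplantation \cite{KST}, the threshold cannot be lowered if $V$ is smooth and positive definite on some open set.

\begin{cor}\label{cor:br}
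For $V$ as in Theorem \ref{thm:main} and $1\leq p\leq\infty$, the Bochner--Riesz means $(1-r\opL)_+^\delta$ are uniformly bounded on $L^p$ if $\delta>(d-1)|1/p-1/2|$. In the plane this threshold is optimal for every $p$: there is a coefficient with $1\leq V\leq3$ for which uniform boundedness fails whenever $0\leq\delta<|1/p-1/2|$.
\end{cor}

Matrix coefficients give access to groups of high step.

\begin{cor}\label{cor:groups}
Let $G$ be a stratified group of topological dimension $d\geq2$ whose Lie algebra has an abelian ideal of codimension one. Then \ref{en:l1} and \ref{en:mh} hold, with $s>d/2$, for every homogeneous left-invariant sub-Laplacian on $G$.
\end{cor}

This applies to the model filiform groups of every step, a case raised in \cite{DM1}, and the threshold is optimal by \cite{MMN}. Step two is the Heisenberg group \cite{He93,MuS}. Step three is the Engel group, recently treated by Han and Yang \cite{HY}.

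One would like to have no assumption on $V$ at all. The next two results describe what happens then.

\begin{thm}\label{thm:lp}
Let $V$ be any diagonal coefficient. For $s>d/2$, $1<p<\infty$ and $\eta$ as above,
\[
\|\mm(\opL)\|_{L^p\to L^p}\lesssim_{s,p}\sup_{t>0}\|\mm(t\cdot)\eta\|_{L^\infty_s},
\]
with a constant independent of $V$.
\end{thm}

\begin{thm}\label{thm:plane}
Let $n_1=n_2=1$. If $s>3/2$, then the estimate \ref{en:l1} holds for every locally integrable $V\geq0$, with a constant independent of $V$. If $s<3/2$, then it fails for $V(x)=\sinh^2x$.
\end{thm}

In particular, doubling cannot be dropped from Theorem \ref{thm:main}. For $V(x)=e^{2x}$, $\opL$ is the distinguished Laplacian of the $ax+b$ group, where the threshold $3/2$ is known (see \cite{HS,AKRZ}); our counterexample is derived from that case. We leave open the case of nondiagonal $V$ with $n_1\geq2$. For nondoubling $V$, we do not treat the weak type $(1,1)$, nor the $L^1$ bounds when $d>2$.

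\subsection{Strategy of the proof}
The Fourier transform in $y$ turns $\opL$ into the family $\opH[V_\xi]$, where $\opH[W]=-\Delta+W$. In \cite{DM1,DM2}, decay in $y$ is obtained by differentiating eigenvalues and eigenfunctions in $\xi$, and this is what requires regularity of $V$. We differentiate the heat operator $P_\xi=e^{-\opH[V_\xi]}$ instead. If $V$ is scalar, the Feynman--Kac formula shows that $P_\xi$ satisfies symbol estimates in $\xi$, whatever $V$ is. Each scale-invariant derivative of $e^{itP_\xi}$ then costs one power of $t$, as it does for the Euclidean Laplacian. This gives Theorem \ref{thm:lp}.

Theorem \ref{thm:main} needs two more ingredients. First, for a multiplier oscillating at frequency $T$, the relevant $\xi$ are covered by $(\log T)^{O(1)}$ regions, on each of which such symbol estimates hold in the part of $\RR^{n_1}$ that waves can reach. Second, the local spectral measures of $\opH[\tau W]$ have bounded density after averaging in $\tau$. We prove this by moving $\tau$ into the complex plane, where the potential acts as a damping term.

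Several tools are borrowed. The use of $e^{itP}P$, with $P$ a heat operator, is classical, and we follow Hebisch \cite{He90}. Schr\"odinger operators depending on a parameter are also used to obtain multiplier theorems in \cite{He00,JST}. Spectral averaging comes from the theory of random operators (see \cite{CHK}), and Morawetz multipliers are applied to the Helmholtz equation in \cite{PV}. The passage from a single-scale $L^1$ bound to Theorem \ref{thm:main} is quoted from \cite{DM1}.

\subsection{Structure of the paper}
Section \ref{s:prop} contains the propagation estimate and the proof of Theorem \ref{thm:lp}. Sections \ref{s:heat} and \ref{s:avg} study doubling coefficients, in preparation for the proof of Theorem \ref{thm:main} and its corollaries in Section \ref{s:main}. The positive part of Theorem \ref{thm:plane} is proved in Section \ref{s:plane}, and the two counterexamples are in Section \ref{s:ex}.

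\subsection{Notation}
The operator $\opH[W]$ is defined by its form on $H^1\cap L^2(W\,dx)$, and $\opL$ is the direct integral of the $\opH[V_\xi]$ under the partial Fourier transform $\FF$ in $y$. Points of $\RR^d$ are written $z=(x,y)$, and $\Kern_S$ is the kernel of $S$. Elements of the Sobolev spaces $L^q_s(\RR)$ are identified with their continuous representatives. Constants in $\lesssim$ and $\simeq$ may depend on the dimensions, on $\kappa$, and on auxiliary exponents such as $N$ and $\epsilon$. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$. We fix a smooth nonincreasing function $\psi$ with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$.

\section{A propagation estimate for arbitrary coefficients}\label{s:prop}

\subsection{Summary of the results}
Let $b$ be the Brownian motion on $\RR^{n_1}$ with generator $\Delta$. Let $\WW_{x,x'}$ be the conditional Wiener measure on paths joining $x$ to $x'$ in time $1$; its mass is $g(x-x')$, where $g(x)=(4\pi)^{-n_1/2}e^{-|x|^2/4}$. For an open set $D\subseteq\RR^{n_1}$, let $P^D_\xi$ be the self-adjoint operator with kernel
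\[
P_\xi^D(x,x')=\int\chr_{\{b([0,1])\subseteq D\}}\,e^{-\Sigma\xi\cdot\xi}\,d\WW_{x,x'},\qquad\Sigma=\int_0^1V(b_s)\,ds.
\]
The superscript is omitted when $D=\RR^{n_1}$. By the Feynman--Kac formula \cite{Si}, $P_\xi=e^{-\opH[V_\xi]}$. The matrix $\Sigma$ is finite almost surely, for almost all endpoints, and $e^{-\Sigma\xi\cdot\xi}$ is the Fourier transform of a probability measure. The same holds at any time $t>0$, so $e^{-t\opL}$ is a symmetric Markov semigroup.

For $q\in\{2,\infty\}$ and $T\geq2$, a \emph{$q$-atom of scale $T$} is a smooth function $\mm$ supported in $[1/8,2]$ with $\|\mm^{(k)}\|_q\lesssim_kT^k$ for all $k\geq0$. Suppose that $\supp\mm\subseteq[1/4,1]$ and $\|\mm\|_{L^q_s}\leq1$, where $s>1/2$. Multiplying the Littlewood--Paley pieces of $\mm$ by a fixed cutoff gives a uniformly convergent expansion
\begin{equation}\label{eq:atoms}
\mm=\sum_{l\geq1}2^{-ls}\mm_l,\qquad\mm_l\text{ a $q$-atom of scale }2^l.
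\end{equation}
If $\mm$ is an atom of scale $T$, then Fourier inversion for $u\mapsto\mm(-\log u)/u$ gives
\begin{equation}\label{eq:h}
\mm(\lambda)=e^{-\lambda}\int h(t)e^{ite^{-\lambda}}dt,\qquad\int|h(t)|(1+|t|/T)^Ndt\lesssim_NT^{1/2}.
\end{equation}
Define the following elements of $L^2(\RR^{n_1})$:
\[
F^D_\xi(t)=e^{itP^D_\xi}\big[P^D_\xi(\cdot,0)\big],\qquad\Phi^D_\xi=\int h(t)F^D_\xi(t)\,dt.
\]
Kernel estimates are needed for almost every base point $z'$, and we always translate that point to the origin. Then $\Kern_{\mm(\opL)}(\cdot,0)=\FF^{-1}\Phi$, and the spectral theorem gives
\begin{equation}\label{eq:trivial}
\|\Phi_\xi\|_2\lesssim\|\mm\|_\infty\|P_\xi(\cdot,0)\|_2\lesssim\|\mm\|_\infty.
\end{equation}

\begin{prp}\label{prp:prop}
Let $\mm$ be an atom of scale $T$ and $\chi\in C_c^\infty(\RR^{n_2})$. Assume that, for all $\alpha$ and all $\xi$ near $\supp\chi$,
\begin{equation}\label{eq:symbol}
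|\partial^\alpha\chi(\xi)|\lesssim_\alpha1,\qquad|\partial_\xi^\alpha P^D_\xi(x,x')|\lesssim_\alpha g(x-x')^{1/4}.
\end{equation}
Then $\|(1+|z|/T)^N\FF^{-1}(\chi\Phi^D)\|_2\lesssim_NT^{1/2}|\supp\chi|^{1/2}$ for all $N$.
\end{prp}

We will check \eqref{eq:symbol} by means of the following bound for directional derivatives, which follows from the chain rule applied to $\xi\mapsto\Sigma^{1/2}\xi$:
\begin{equation}\label{eq:gauss}
|\partial_{\theta_1}\cdots\partial_{\theta_k}e^{-\Sigma\xi\cdot\xi}|\lesssim_ke^{-\Sigma\xi\cdot\xi/2}\prod_i(\Sigma\theta_i\cdot\theta_i)^{1/2}.
\end{equation}
If $V$ is diagonal, then the coordinate vectors $e_i$ satisfy
\begin{equation}\label{eq:diag}
\Sigma e_i\cdot e_i\leq\xi_i^{-2}\,\Sigma\xi\cdot\xi.
\end{equation}

\subsection{Proof of the propagation estimate}
Write $P=P^D_\xi$. Let $S\geq1$, and let $\phi$ be real, bounded and $S^{-1}$-Lipschitz. Since $0\leq P(x,x')\leq g(x-x')$,
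\[
\|e^\phi Pe^{-\phi}-P\|_{2\to2}\leq\int g(x)(e^{|x|/S}-1)\,dx\lesssim1/S.
\]
As $P$ is self-adjoint, it follows that $\|e^\phi e^{itP}e^{-\phi}\|_{2\to2}\leq e^{C|t|/S}$. Letting $\phi$ increase to $|x|/S$, we get, for all $D$ and $\xi$,
\begin{equation}\label{eq:xdecay}
\|e^{|x|/S}F^D_\xi(t)\|_2\lesssim1\qquad(|t|\leq S).
\end{equation}

By \eqref{eq:symbol}, the $\xi$-derivatives of $P$ are bounded in operator norm, and those of $P(\cdot,0)$ are bounded in $L^2$. Iterating Duhamel's formula
\[
\partial e^{itP}=i\int_0^te^{i(t-s)P}(\partial P)e^{isP}ds
\]
gives $\|\partial^\alpha_\xi(\chi F^D_\xi(t))\|_2\lesssim_\alpha(1+|t|)^{|\alpha|}$. Plancherel's theorem and \eqref{eq:xdecay}, with $S=1+|t|$, now yield
\[
\|(1+|z|/(1+|t|))^N\FF^{-1}(\chi F^D(t))\|_2\lesssim_N|\supp\chi|^{1/2}.
\]
Integrating against $h$ and using \eqref{eq:h} proves Proposition \ref{prp:prop}. \qed

\subsection{Proof of Theorem \ref{thm:lp}}
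Choose a smooth $\eta_0\geq0$, supported in $[1/4,1]$, with $\sum_{l\in\ZZ}\eta_0(2^l\cdot)^3=1$ on $(0,\infty)$. For $j\in\ZZ^{n_2}$ put $\chi_j(\xi)=\prod_i\eta_0(2^{j_i}|\xi_i|)$. By \eqref{eq:gauss} and \eqref{eq:diag}, the hypothesis \eqref{eq:symbol} holds for $\chi_0$ and $D=\RR^{n_1}$, uniformly in $V$.

Fix $a>d/2$ and $\epsilon>0$ with $a(1+\epsilon)<s$. For an $\infty$-atom of scale $T$, use \eqref{eq:trivial} on $\{|z|\leq T^{1+\epsilon}\}$ and Proposition \ref{prp:prop} elsewhere. This gives $\|(1+|z|)^a\FF^{-1}(\chi_0\Phi)\|_2\lesssim T^{a(1+\epsilon)}$. We sum over \eqref{eq:atoms}, apply the result to the adjoint operator, and use the Cauchy--Schwarz inequality. For $\supp\mm\subseteq[1/4,1]$ we obtain
\begin{equation}\label{eq:pointwise}
|\mm(\opL)\chi_0(D_y)f|^2\lesssim\|\mm\|_{L^\infty_s}^2\;|f|^2*(1+|\cdot|)^{-2a},
\end{equation}
where $D_y=-i\nabla_y$ and the convolution is Euclidean.

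Now let $\sup_t\|\mm(t\cdot)\eta\|_{L^\infty_s}=1$. Put $\phi(\lambda)=e^{-\lambda}-e^{-2\lambda}$ and
\[
Q_{l,j}=\phi(2^l\opL)\chi_j(D_y),\qquad S_{l,j}=\mm(\opL)\,(\eta_0^3\phi^{-2})(2^l\opL)\,\chi_j(D_y).
\]
Since $\opL$ is injective, $\mm(\opL)=\sum_{l,j}Q_{l,j}S_{l,j}Q_{l,j}$. The sums $\sum_l\pm\phi(2^l\lambda)$ have the form $\lambda\int_0^\infty e^{-t\lambda}v(t)\,dt$ with $|v|\leq1$. By Stein's theorem for symmetric Markov semigroups \cite[Chapter IV]{St}, such functions of $\opL$ are uniformly bounded on $L^p$. The Marcinkiewicz theorem in $y$ and Khinchin's inequality then give
\[
\Big\|\Big(\sum|Q_{l,j}f|^2\Big)^{1/2}\Big\|_p\lesssim_p\|f\|_p\qquad(1<p<\infty).
\]
Dilations of the individual coordinates of $y$, and dilations of $x$, preserve the class of operators under consideration, up to a constant factor. Hence \eqref{eq:pointwise} implies $\int|S_{l,j}f|^2w\lesssim\int|f|^2\mathcal Mw$ for $w\geq0$, where $\mathcal M$ is the strong maximal operator. For $2<p<\infty$, $\mathcal M$ is bounded on $L^{(p/2)'}$, so the family $(S_{l,j})$ is bounded on $L^p(\ell^2)$. Therefore
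\[
|\langle\mm(\opL)f,f'\rangle|\leq\sum|\langle S_{l,j}Q_{l,j}f,Q_{l,j}f'\rangle|\lesssim\|f\|_p\|f'\|_{p'}.
\]
The other values of $p$ follow by duality and the spectral theorem. \qed

\section{Heat kernel bounds and confinement}\label{s:heat}

\subsection{Summary of the results}
In this section $V_\xi\in\DD(\kappa)$ for all $\xi\neq0$. Thus $q_x(\xi)=\rho_{V_\xi}(x,1)$ is a positive definite quadratic form. With $\gamma=\kappa+n_1$, every $W\in\DD(\kappa)$ satisfies
\begin{equation}\label{eq:slow}
\rho_W(x,r)\leq\kappa(1+|x-x'|/r)^\gamma\rho_W(x',r).
\end{equation}

\begin{prp}\label{prp:heat}
For all $k,N\geq0$,
\[
|\partial_{\theta_1}\cdots\partial_{\theta_k}P^D_\xi(x,x')|\lesssim_{k,N}\chr_D(x')\,\frac{g(x-x')^{1/4}}{(1+q_{x'}(\xi))^{N}}\prod_iq_{x'}(\theta_i)^{1/2}.
\]
If $V$ is diagonal, any factor of the form $q_{x'}(e_i)^{1/2}$ may be replaced by $|\xi_i|^{-1}$.
\end{prp}

\begin{prp}\label{prp:confine}
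Let $\mm$ be an atom of scale $T$, let $\epsilon\in(0,1)$, and set
\[
\Gamma_\xi=\{x:|x|\geq T^3\text{ or }q_x(\xi)\geq T^\epsilon\}.
\]
Let $D_\xi$ be the component of $\RR^{n_1}\setminus\Gamma_\xi$ containing $0$, with $D_\xi=\emptyset$ if $0\in\Gamma_\xi$. If $D\supseteq D_\xi$, then $\|\Phi_\xi-\Phi^D_\xi\|_2$ is negligible, uniformly in $\xi$ and $D$.
\end{prp}

\subsection{Moments of the path integral}
Proposition \ref{prp:heat} follows from \eqref{eq:gauss}, \eqref{eq:diag}, the bound $e^{-t}\lesssim_N\min\{1,t^{-N}\}$, H\"older's inequality, and the next lemma.

\begin{lem}
Let $W\in\DD(\kappa)$ and $A_t=\int_0^tW(b_s)\,ds$. For every $p\in\RR$,
\[
\int A_1^p\,d\WW_{x,x'}\lesssim_p\rho_W(x',1)^pg(x-x')^{1/4}.
\]
\end{lem}

\begin{proof}
Write $\rho=\rho_W$. We first show that the motion started at $x$ satisfies
\begin{equation}\label{eq:moments}
\EE_xA_{r^2}^p\lesssim_p\rho(x,r)^p.
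\end{equation}
By scaling we may take $r=1$. Summing over dyadic annuli and using \eqref{eq:slow}, we find, for integers $k\geq0$,
\[
\int_0^1\EE_x[W(b_s)\rho(b_s,1)^k]\,ds\lesssim_k\rho(x,1)^k\int_0^1\rho(x,\sqrt s)\frac{ds}s\lesssim\rho(x,1)^{k+1}.
\]
As in Khas'minskii's lemma, the Markov property gives
\[
\EE_xA_1^{k+1}\leq(k+1)\int_0^1\EE_x[W(b_s)\,\EE_{b_s}A_1^k]\,ds.
\]
Induction and H\"older's inequality prove \eqref{eq:moments} for $p\geq0$.

Also $\EE_xA_1\gtrsim\rho(x,1)$. So, by the Paley--Zygmund inequality and scaling, there is $c>0$ with $\PP_u(A_{r^2}\geq c\rho(u,r))\geq c$ for all $u$ and $r$. For $u\in B(x,1)$ and integers $k\geq1$ we have $\rho(u,1/k)\gtrsim k^{-\kappa}\rho(x,1)$. The Markov property at the times $i/k^2$, $0\leq i<k$, therefore gives
\[
\PP_x\big(A_1<c'k^{-\kappa}\rho(x,1)\big)\leq(1-c)^k+\PP_x\Big(\max_{s\leq1/k}|b_s-x|\geq1\Big)\lesssim e^{-c''k}.
\]
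This proves \eqref{eq:moments} for $p<0$.

The heat kernel at time $1/2$ is bounded. Hence $\WW_{x,x'}\lesssim\PP_x$ on events depending on the first half of the path, and the reversed second half is controlled by $\PP_{x'}$ in the same way. Thus $\int A_1^{2p}d\WW_{x,x'}\lesssim\rho(x,1)^{2p}+\rho(x',1)^{2p}$. The lemma follows from the Cauchy--Schwarz inequality and \eqref{eq:slow}.
\end{proof}

\subsection{Proof of the confinement estimate}
It suffices to compare $\Phi^D_\xi$ with $\Phi^{D_\xi}_\xi$, because $D=\RR^{n_1}$ is allowed. Put $P=P_\xi^D$ and $P'=P_\xi^{D_\xi}$, and let $x'\in D_\xi\cup\{0\}$. Only paths meeting $\Gamma_\xi$ contribute to $(P-P')(x,x')$. If $x'$ is at distance at least $T^{\epsilon/(2\gamma)}$ from $\Gamma_\xi$, these paths have negligible measure. Otherwise, either $|x'|\geq T^3/2$, or $q_{x'}(\xi)\gtrsim T^{\epsilon/2}$ by \eqref{eq:slow}; in the latter case $P(x,x')$ is negligible by Proposition \ref{prp:heat}. Since also $0\leq(P-P')(x,x')\leq g(x-x')$, in all cases
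\[
|(P-P')(x,x')|\,e^{-|x'|/T^2}\lesssim_NT^{-N}g(x-x')^{1/2}.
\]
Now
\[
F^D_\xi(t)-F_\xi^{D_\xi}(t)=e^{itP}\big[(P-P')(\cdot,0)\big]+i\int_0^te^{i(t-s)P}(P-P')F^{D_\xi}_\xi(s)\,ds,
\]
and $F_\xi^{D_\xi}(s)$ vanishes outside $D_\xi$. By \eqref{eq:xdecay} with $S=T^2$, the right-hand side is negligible in $L^2$ for $|t|\leq T^2$. The remaining $t$ contribute negligibly by \eqref{eq:h}. This proves Proposition \ref{prp:confine}. \qed

\section{An averaged spectral projector bound}\label{s:avg}

\subsection{Summary of the results}
The next theorem takes the place of the eigenfunction estimates of \cite{DM2}.

\begin{thm}\label{thm:avg}
Assume that $V_\xi\in\DD(\kappa)$ for all $\xi\neq0$. For every atom $\mm$ and every solid ellipsoid $\Omega\subseteq\RR^{n_2}$ centred at the origin,
\[
\int_\Omega\|\Phi_\xi\|_2^2\,d\xi\lesssim|\Omega|\,\|\mm\|_2^2.
\]
\end{thm}

It rests on a uniform estimate for a damped Helmholtz equation. We write $\|u\|_*=\sup_a\|u\|_{L^2(B(a,1))}$.

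\begin{prp}\label{prp:damped}
Let $W\in\DD(\kappa)$ and $\zeta=\lambda+i\beta$, with $\lambda\in[1/8,2]$ and $0<\beta\leq1$. Let $f\in L^2$ be supported in a unit ball. If $u\in H^1\cap L^2(W\,dx)$ is a weak solution of
\begin{equation}\label{eq:damped}
-\Delta u+(1-i)Wu-\zeta u=f,
\end{equation}
then $\|u\|_*\lesssim\|f\|_2$.
\end{prp}

\subsection{An inequality of Fefferman--Phong type}
We include a proof of the following known inequality (cf.\ \cite{Sh}).

\begin{lem}\label{lem:fp}
If $W\in\DD(\kappa)$, $B=B(a,r)$ and $u\in H^1(B)$, then
\[
\int_B|u|^2\lesssim r^2\int_B|\nabla u|^2+\frac{r^2}{\rho_W(a,r)}\int_BW|u|^2.
\]
\end{lem}

\begin{proof}
We may assume that $r=1$ and $\int_BW=1$. Let $u_B$ be the mean of $u$. From $|u(x)-u_B|\lesssim\int_B|\nabla u(x')|\,|x-x'|^{1-n_1}dx'$ we get
\[
\int_BW|u-u_B|\lesssim\sum_{l\geq0}2^{l(n_1-1)}\int_B|\nabla u|\,w_l,\qquad w_l(x')=\int_{B\cap B(x',2^{1-l})}W.
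\]
On $B$ we have $\|w_l\|_1\lesssim2^{-ln_1}$ and $\|w_l\|_\infty\lesssim2^{-l(n_1-2+1/\kappa)}$, so $\|w_l\|_2\lesssim2^{-l(n_1-1+1/(2\kappa))}$. Hence $|u_B|\lesssim\|\nabla u\|_{L^2(B)}+(\int_BW|u|^2)^{1/2}$, and Poincar\'e's inequality finishes the proof.
\end{proof}

\subsection{Proof of the damped resolvent estimate}
Let $\|f\|_2=1$. Test \eqref{eq:damped} against $u$ and take imaginary parts; then test against $\varphi^2u$, for a cutoff $\varphi$, and take real parts. We obtain
\begin{gather}
\int W|u|^2+\beta\|u\|_2^2\leq\|u\|_*,\label{eq:imag}\\
\int_{B(a,1)}|\nabla u|^2\lesssim\int_{B(a,2)}(|u|^2+|f||u|).\label{eq:cacc}
\end{gather}

Let $w=\min\{1,\rho_W(\cdot,1)\}$. By \eqref{eq:slow}, $w(a)\simeq w(a')$ for $|a-a'|\leq2$. Integrate Lemma \ref{lem:fp} against $r^{-n_1}w(a)\,da$, with $r\leq1$, and \eqref{eq:cacc} against $w(a)\,da$:
\[
\int w|u|^2\leq Cr^2\int w|\nabla u|^2+C_r\int W|u|^2,\qquad\int w|\nabla u|^2\lesssim\int w|u|^2+\|u\|_*.
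\]
Taking $r$ small and using \eqref{eq:imag}, we conclude that
\begin{equation}\label{eq:wu}
\int w|u|^2\lesssim\|u\|_*.
\end{equation}

Let $v=\phi*u$, where $\phi$ is a standard mollifier of radius $r\leq1$. By \eqref{eq:cacc}, $\|u-v\|_*\lesssim r\|\nabla u\|_*\lesssim r(\|u\|_*+1)$. Fix $r$ so small that $\|u\|_*\leq2\|v\|_*+1$. Put $U(a)=\|u\|_{L^2(B(a,1))}$ and
\[
f_1=(-\Delta-\lambda)v=\phi*f-(1-i)\phi*(Wu)+i\beta v.
\]
Letting the derivatives fall on $\phi$ shows that $|v|+|\nabla v|+|f_1|\lesssim U$. In particular $|f_1|U\lesssim wU^2$ where $w=1$. Where $w(a)<1$ we use instead
\[
|\phi*(Wu)|(a)\lesssim w(a)^{1/2}\Big(\int_{B(a,1)}W|u|^2\Big)^{1/2}.
\]
Together with \eqref{eq:imag} and \eqref{eq:wu}, these bounds give
\begin{equation}\label{eq:J}
J:=\int|f_1|(|v|+|\nabla v|)\lesssim\|u\|_*.
\end{equation}

For $R\geq1$, let $X$ and $Y$ be the suprema in $a$ of $\int_{B(a,R)}|v|^2$ and $\int_{B(a,R)}|\nabla v|^2$. With $\Psi(x)=(R^2+|x-a|^2)^{1/2}$, the Morawetz identity reads
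\[
2\int\nabla^2\Psi\,\nabla v\cdot\nabla\bar v=\frac12\int(\Delta^2\Psi)|v|^2+\Re\int f_1\,(2\nabla\Psi\cdot\nabla\bar v+\bar v\Delta\Psi).
\]
Here $\nabla\Psi$ and $\Delta\Psi$ are uniformly bounded, $\nabla^2\Psi\geq R^2\Psi^{-3}$, and
\[
\Delta^2\Psi=-(n_1-1)(n_1-3)\Psi^{-3}-6(n_1-3)R^2\Psi^{-5}-15R^4\Psi^{-7}.
\]
This is negative if $n_1\geq3$. If $n_1\leq2$ it is $O(\Psi^{-3})$, and $\int\Psi^{-3}|v|^2\lesssim R^{-3}X$. In either case $Y\lesssim R^{-2}X+RJ$. On the other hand, testing $(-\Delta-\lambda)v=f_1$ against $\varphi^2v$, with $\varphi$ a cutoff adapted to $B(a,R)$, gives $X\lesssim Y+J$, since $\lambda\geq1/8$. The constants do not depend on $R$, so a large fixed $R$ yields $X\lesssim J$. By \eqref{eq:J}, $\|u\|_*^2\lesssim1+\|u\|_*$, which proves Proposition \ref{prp:damped}. \qed

\subsection{Averaging in the coupling constant}
We now prove Theorem \ref{thm:avg}. Let $W,\zeta,f$ be as in Proposition \ref{prp:damped}. For $\Re\tau>0$, the operators $\opH[\tau W]$ form a holomorphic family defined by closed sectorial forms with a common domain \cite[Chapter VII, \S4]{Ka}. If $\Im\tau\leq0$, their numerical range lies in the closed lower half-plane. Hence
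\[
\tau\mapsto\Im\langle(\opH[\tau W]-\zeta)^{-1}f,f\rangle
\]
is a bounded nonnegative harmonic function on the quadrant $\{\Re\tau>0>\Im\tau\}$, continuous up to $(0,\infty)$. Its value at $1-i$ is $O(\|f\|_2^2)$ by Proposition \ref{prp:damped}. The harmonic measure at $1-i$ has density bounded below on $[1,2]$, so
\[
\int_1^2\Im\langle(\opH[\tau W]-\lambda-i\beta)^{-1}f,f\rangle\,d\tau\lesssim\|f\|_2^2.
\]
Let $\widetilde\mm(\lambda)=e^\lambda\mm(\lambda)$. Integrating against $|\widetilde\mm(\lambda)|^2d\lambda$ and letting $\beta\to0$ gives
\begin{equation}\label{eq:avg}
\int_1^2\|\widetilde\mm(\opH[\tau W])f\|_2^2\,d\tau\lesssim\|\mm\|_2^2\|f\|_2^2.
\end{equation}
By Minkowski's inequality, the left-hand side is also $O(\|\mm\|_2^2)$ for any $f$ with $|f|\leq g$.

Take $W=V_\xi$. For $1\leq\tau\leq2$,
\[
P_{\sqrt\tau\xi}(\cdot,0)=\sum_{k\geq0}(2-\tau)^kf_k,\qquad f_k(x)=\int\frac{A_1^k}{k!}e^{-2A_1}d\WW_{x,0}\leq2^{-k}g(x).
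\]
Applying the last bound to each $2^kf_k$, we obtain $\int_1^2\|\Phi_{\sqrt\tau\xi}\|_2^2\,d\tau\lesssim\|\mm\|_2^2$ for all $\xi\neq0$. The theorem follows by polar coordinates and a dyadic decomposition of each ray. \qed

\section{Proof of the multiplier theorem for doubling coefficients}\label{s:main}

\subsection{Reduction to a single scale}
We quote the following result. Part (a) is \cite[Theorem 6.1(ii)]{Ma}, as recalled in \cite[Section 2]{DM1}, and part (b) is \cite[Theorem 2.1]{DM1}.

\begin{thm}\label{thm:abstract}
Let $\opL$ be a nonnegative self-adjoint operator on $L^2$ of a doubling metric measure space. Suppose that, for some $k>0$ and all $N$ and $r>0$,
\[
|\Kern_{e^{-r^k\opL}}(z,z')|\lesssim_N|B(z',r)|^{-1}(1+\dist(z,z')/r)^{-N}.
\]
\begin{enumerate}[label=(\alph*)]
\item There is $s_0$ such that, if $\supp\mm\subseteq[-1,1]$ and $r>0$, then for almost all $z'$
\[
\int|\Kern_{\mm(r^k\opL)}(z,z')|(1+\dist(z,z')/r)\,dz\lesssim\|\mm\|_{L^\infty_{s_0}}.
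\]
\item Let $\varsigma\geq1/2$. If \ref{en:l1} holds for all $s>\varsigma$ and all $\mm$ supported in $[1/4,1]$, then \ref{en:l1} and \ref{en:mh} hold in full for all $s>\varsigma$.
\end{enumerate}
\end{thm}

Let $V$ be as in Theorem \ref{thm:main}. Let $|\cdot|_{x,r}$ be the norm dual to $\xi\mapsto\rho_{V_\xi}(x,r)^{1/2}$, and set
\[
\varrho(z,z')=\inf\{r>0:|x-x'|\leq r,\ |y-y'|_{x',r}\leq1\}.
\]
For $t\geq1$ we have $t^{-\kappa/2}|y|_{x,r}\lesssim|y|_{x,tr}\lesssim t^{-1/(2\kappa)}|y|_{x,r}$. By \eqref{eq:slow}, $|y|_{x,r}\simeq|y|_{x',r}$ if $|x-x'|\lesssim r$. It follows that $\varrho$ is symmetric and satisfies the triangle inequality up to constants. Its balls have measure comparable to $r^{n_1}|\{y:|y|_{x',r}\leq1\}|$, which is doubling in $r$. By \cite{MaSe} there is a metric $\dist\simeq\varrho^a$ for some $a>0$.

The substitutions $(x,y)\mapsto(x'+rx,y'+By)$, with $B$ invertible, and diagonal if $V$ is, turn $r^2\opL$ into an operator satisfying the same hypotheses with the same $\kappa$. So, in estimating $\Kern_{\mm(r^2\opL)}(\cdot,z')$, we may assume that
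\begin{equation}\label{eq:normal}
r=1,\qquad z'=0,\qquad q_0(\xi)=|\xi|^2.
\end{equation}
Then the unit ball at $0$ has measure $\simeq1$, and each of $1+|z|$ and $1+\varrho(z,0)$ is controlled by a fixed power of the other. Proposition \ref{prp:heat} and Fourier inversion give $|\Kern_{e^{-\opL}}(z,0)|\lesssim_N(1+|z|)^{-N}$. Thus Theorem \ref{thm:abstract} applies with $k=2/a$.

Let $\mm$ be a $2$-atom of scale $T$. By part (a), applied to $\mm(2\cdot)$, there is a constant $C_0$ such that $\int_{|z|>T^{C_0}}|\Kern_{\mm(\opL)}(z,0)|\,dz\lesssim1$. In view of part (b) and \eqref{eq:atoms}, it remains to show that, for every $\epsilon\in(0,1)$,
\begin{equation}\label{eq:goal}
\int_{|z|\leq T^{C_0}}|\FF^{-1}\Phi|\lesssim T^{d/2+d\epsilon}.
\end{equation}
By \eqref{eq:trivial} we may assume that $T$ is large. Put $K=T^\epsilon$.

\subsection{A partition of the frequency space}

\begin{lem}\label{lem:cover}
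There are $(\log T)^{O(1)}$ triples $(\chi_\nu,p_\nu,D_\nu)$, each consisting of a smooth function, a quadratic form $p_\nu\geq q_0$ and an open set, such that:
\begin{enumerate}[label=(\alph*)]
\item $0\leq\sum_\nu\chi_\nu\leq1$, and the sum equals $1$ on $\{|\xi|\leq K\}$;
\item if $\xi\in\supp\chi_\nu$, then $p_\nu(\xi)\lesssim K^2$ and $D_\xi\subseteq D_\nu$;
\item \eqref{eq:symbol} holds for $\chi_\nu$ and $D_\nu$ in $p_\nu$-orthonormal coordinates, uniformly in $\nu$ and $T$.
\end{enumerate}
\end{lem}

\begin{proof}
Given quadratic forms $p_0\leq\dots\leq p_J$ with $p_{j+1}\lesssim p_j$, put
\begin{equation}\label{eq:chi}
\chi_j=\psi(p_j/K^2)-\psi(p_{j+1}/K^2)\quad(j<J),\qquad\chi_J=\psi(p_J/K^2).
\end{equation}
These functions add up to $\psi(p_0/K^2)$, and $\chi_j$ has bounded derivatives in $p_j$-orthonormal coordinates. On its support, $p_j\leq2K^2$, and also $p_{j+1}\geq K^2$ if $j<J$.

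\emph{Diagonal coefficients.} Apply \eqref{eq:chi} to the forms $2^jt^2$ in one variable $t$, with $2^J\simeq T^{3\gamma}$. For $\nu\in\{0,\dots,J\}^{n_2}$ let
\[
\chi_\nu(\xi)=\prod_i\chi_{\nu_i}(\xi_i),\qquad p_\nu(\xi)=\sum_i2^{\nu_i}\xi_i^2,\qquad D_\nu=B(0,T^3).
\]
Properties (a) and (b) are clear. If $\nu_i<J$, then $|\xi_i|^{-1}\lesssim2^{\nu_i/2}$ near $\supp\chi_\nu$. If $\nu_i=J$, then $q_{x'}(e_i)^{1/2}\lesssim2^{\nu_i/2}$ on $D_\nu$, by \eqref{eq:slow}. So (c) follows from Proposition \ref{prp:heat}.

\emph{The case $n_1=1$.} Let $a_0=0$ and $p_0=q_0$. Given $p_j$, let $a_{j+1}$ be the least integer $a\in[0,T^3]$ for which the inequality of forms $q_a\leq p_j$ fails, and let $p_{j+1}=p_j+q_{a_{j+1}}$. If there is no such integer, stop, and put $J=j$ and $a_{J+1}=T^3$.

The integers $a_0,\dots,a_J$ are strictly increasing. By \eqref{eq:slow},
\begin{equation}\label{eq:qp}
q_x\lesssim p_j\qquad(0\leq x\leq a_{j+1}),
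\end{equation}
so $p_{j+1}\lesssim p_j$; moreover $p_J\lesssim T^{3+3\gamma}p_0$. The eigenvalues of $p_{j+1}$ relative to $p_j$ are at least $1$, and one of them exceeds $2$. Thus $\det p_{j+1}\geq2\det p_j$, whence $J\lesssim\log T$.

Define $\chi_j$ by \eqref{eq:chi}, and let $\xi\in\supp\chi_j$. If $j<J$, then $q_{a_i}(\xi)\geq K^2/(J+1)\geq K$ for some $i\leq j+1$. So $\Gamma_\xi$ meets $[0,a_{j+1}]$, and this is trivially true for $j=J$.

Mark these objects with a superscript $+$, and mark with $-$ those obtained in the same way from $V(-x)$. For $\nu=(j,l)$ let
\[
\chi_\nu=\chi_j^+\chi_l^-,\qquad p_\nu=p_j^++p_l^-,\qquad D_\nu=(-a^-_{l+1},a^+_{j+1}).
\]
We have checked (a) and (b), and (c) follows from \eqref{eq:qp} and Proposition \ref{prp:heat}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k_\nu=\FF^{-1}(\chi_\nu\Phi^{D_\nu})$. By \eqref{eq:trivial} and Proposition \ref{prp:heat}, $\|\Phi_\xi\|_2\lesssim_NT(1+|\xi|)^{-N}$. This bound, Lemma \ref{lem:cover}(a),(b) and Proposition \ref{prp:confine} show that $\FF^{-1}\Phi-\sum_\nu k_\nu$ is negligible in $L^2$. It is therefore negligible in $L^1(\{|z|\leq T^{C_0}\})$.

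The norm $\|k_\nu\|_1$ is unaffected by a linear change of the variable $\xi$, so we compute it in $p_\nu$-orthonormal coordinates. In these, $\supp\chi_\nu$ lies in a ball of radius $O(K)$ about the origin. Theorem \ref{thm:avg} together with Proposition \ref{prp:confine} gives the first of the following bounds, and Proposition \ref{prp:prop} gives the second:
\[
\|k_\nu\|_2\lesssim K^{n_2/2},\qquad\|(1+|z|/T)^Nk_\nu\|_2\lesssim_NT^{1/2}K^{n_2/2}.
\]
Apply the Cauchy--Schwarz inequality, with the first bound on $\{|z|\leq TK\}$ and the second elsewhere. We get $\|k_\nu\|_1\lesssim(TK)^{d/2}K^{n_2/2}$. Summing over $\nu$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:br}]
Split $(1-\lambda)_+^\delta$ into smooth pieces on which $1-\lambda\simeq2^{-l}$. The corresponding operators have norm $O(2^{-l\delta})$ on $L^2$, and $O(2^{l(s-1/2-\delta)})$ on $L^1$ and $L^\infty$ for any $s>d/2$. Interpolate and sum. The counterexample is in Section \ref{ss:res}.
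\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Let $\mathfrak a$ be the abelian ideal. It contains the derived algebra, so it meets the first layer in a hyperplane. After an orthogonal change of basis, the sub-Laplacian is $-X^2-\sum_iY_i^2$ with $Y_i\in\mathfrak a$. In the coordinates $(x,y)\mapsto\exp(y)\exp(xX)$, $y\in\mathfrak a$, Haar measure is Lebesgue measure, $X=\partial_x$, and $Y_i=(e^{x\operatorname{ad}X}Y_i)\cdot\nabla_y$. The operator thus has the form \eqref{eq:grushin}, with $n_1=1$ and $V_\xi(x)=\sum_i(\xi\cdot e^{x\operatorname{ad}X}Y_i)^2$. This is a polynomial of bounded degree. It is nonzero for $\xi\neq0$, because the vectors $(\operatorname{ad}X)^kY_i$ span $\mathfrak a$. Hence Theorem \ref{thm:main} applies.
\end{proof}

\section{Arbitrary coefficients in the plane}\label{s:plane}

\subsection{Summary of the results}
In this section $n_1=n_2=1$ and $V\geq0$ is any locally integrable function. No constant depends on $V$.

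\begin{prp}\label{prp:res}
If $\|f\|_{L^2([1/8,2])}=1$, $T$ is large and $s>3/2$, then
\[
\Big\|\int_{1/8}^2f(\lambda)(\opL-\lambda-i/T)^{-1}d\lambda\Big\|_{L^1\to L^1}\lesssim_sT^s.
\]
\end{prp}

This implies the positive part of Theorem \ref{thm:plane}. Indeed, a $2$-atom $\mm$ of scale $T$ has the extension
\[
\widetilde\mm(\lambda+i\beta)=\psi(CT|\beta|)\big(\mm(\lambda)+i\beta\mm'(\lambda)-\beta^2\mm''(\lambda)/2\big),
\]
which satisfies $\|\bar\partial\widetilde\mm(\cdot+i\beta)\|_2\lesssim T^3\beta^2$. Apply the proposition, or its complex conjugate, on each horizontal line in the Helffer--Sj\"ostrand formula $\mm(\opL)=\pi^{-1}\iint\bar\partial\widetilde\mm(\lambda+i\beta)(\opL-\lambda-i\beta)^{-1}d\lambda\,d\beta$. This gives $\|\mm(\opL)\|_{1\to1}\lesssim T^s$ for $3/2<s<2$. By \eqref{eq:atoms} and scaling, \ref{en:l1} holds for multipliers supported in $[1/4,1]$. In general, subtract $\mm(0)e^{-\lambda}$ and recall that $e^{-t\opL}$ is an $L^1$ contraction. For $3/2<s<2$, the part of the difference where $\lambda\simeq2^l$ has $L^2_s$ norm $O(2^{-|l|}\|\mm\|_{L^2_s})$ after rescaling, and we can sum over $l\in\ZZ$.

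\subsection{Decomposition into frequency scales}
Fix $\epsilon\in(0,1/4)$ and put $X=T^{1+\epsilon}$. We write $A\lessapprox B$ for $A\lesssim T^{C\epsilon}B$, with $C$ absolute. For $j\in\ZZ$ let $U_j=[j,j+2]$ and
\[
[\phi]_j^2=\iint_{U_j\times U_j}\frac{|\phi(\sigma)-\phi(\sigma')|^2}{|\sigma-\sigma'|^{2+2\epsilon}}\,d\sigma\,d\sigma'.
\]
This is the $H^{1/2+\epsilon}(U_j)$ seminorm, and we also use it for Hilbert-valued functions.

If $\phi$ has a limit at $-\infty$, then $\phi(\log|\xi|)$ is the Fourier transform of a measure of norm $\lesssim|\phi(-\infty)|+\sum_j[\phi]_j$. To see this, let $c_j$ be the mean of $\phi$ on $U_j$, take a smooth partition of unity $\theta_j=\theta(\cdot-j)$ subordinate to the $U_j$, and write
\[
\phi=\phi(-\infty)+\sum_j\theta_j(\phi-c_j)+\sum_j(c_j-c_{j-1})\sum_{i\geq j}\theta_i.
\]
The terms of the first sum are controlled by the embedding $H^{1/2+\epsilon}\subseteq\FF L^1$, after a dilation. In the second sum, $|c_j-c_{j-1}|\lesssim[\phi]_j+[\phi]_{j-1}$, and the functions $1-\sum_{i\geq j}\theta_i(\log|\xi|)$ are dilates of one test function.

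Let $H_\sigma=\opH[e^{2\sigma}V]$, and let $G=G_\sigma$ be the symmetric kernel of $(H_\sigma-\zeta)^{-1}$. Here $\zeta=\lambda+i\beta$, with $\lambda\in[1/16,3]$ and $1/T\leq\beta\leq1$; unless stated otherwise, $\beta=1/T$. Put $F_\sigma(x)=\int f(\lambda)G_\sigma(x,0)\,d\lambda$. As $\sigma\to-\infty$, $G_\sigma(x,0)$ tends to the free kernel $ie^{ik|x|}/(2k)$, where $k=\sqrt\zeta$, whose $L^1$ norm is $O(T)$. So Proposition \ref{prp:res} follows from
\begin{equation}\label{eq:goal2}
\sum_j\int_\RR[F(x)]_j\,dx\lessapprox T^{3/2}.
\end{equation}

Let $\mu(x)=|\int_0^xV|$ and $M=\lceil100\log T\rceil$, and define
\[
I_j=\{x\in[-2X,2X]:e^{2j}\mu(x)\leq T^{-100}\},\qquad Z_j=I_{j-M}\setminus I_j.
\]
The $I_j$ are decreasing intervals containing $0$. We call $I_j$ the free region and $Z_j$ the transition region. Let $R_j$ be the largest power of $2$ not exceeding $\min\{T,1+|I_j|\}$.

\subsection{Estimates for the Green function}
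Let $\En(v)=\int|v'|^2+(1+|e^{2\sigma}|V)|v|^2$, so that $\|v\|_\infty^2\leq\En(v)$. For real $\sigma$, the form of $H_\sigma-\zeta$ has modulus $\gtrsim\En(v)/T$. As in the Combes--Thomas argument, for small $c$ this persists when $|\Im\sigma|\leq c/T$, and after conjugation by $e^{\phi}$ with $\phi$ bounded and $c/T$-Lipschitz. Hence, in that strip,
\begin{equation}\label{eq:ct}
\En\big(e^{c|\cdot-x|/T}G(\cdot,x)\big)\lesssim T^2,\qquad|G(u,x)|\lesssim Te^{-c|u-x|/T}.
\end{equation}
From now on $\sigma$ is real. Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
\|\partial_\sigma^NG(\cdot,x)\|_{H^1}\lesssim_NT^{N+1}.
\end{equation}

\begin{lem}\label{lem:green}
Let $\sigma\in U_j$ and $R=R_j$.
\begin{enumerate}[label=(\alph*)]
\item $|G(u,x)|\lesssim T^2\,|e^{2j}\int_x^uV|^{-1/2}$.
\item There are functions $b_j\geq0$, depending only on $V$, such that $\sum_jb_j(u,v)\lesssim e^{-|u-v|}$ and
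\[
|\partial_\sigma G(x,0)|\lesssim\iint b_j\,d\omega_x\,d\omega_0,\qquad\text{where }\omega_x=\delta_x+|G(u,x)|\,du.
\]
\item For $x\in I_j$ let $a(x)^2=1+(T/R)\Im G(x,x)$. Then $|G(u,x)|\lesssim a(x)\lesssim T/R$ for $u\in I_j$. The mean of $a(x)^4$ over any $\lambda$-interval of length $\simeq1/R$ is $O((T/R)^3)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Say $x<u$. By \eqref{eq:ct}, some $u_0\in[x,u]$ satisfies $|G(u_0,x)|^2e^{2j}\int_x^uV\lesssim T^2$. On $[u_0,\infty)$, let $\phi$ be the decaying solution of $(H_\sigma+1)\phi=0$ with $\phi(u_0)=1$; then $0\leq\phi(t)\leq e^{u_0-t}$. The function $v=G(\cdot,x)-G(u_0,x)\phi$ vanishes at $u_0$ and solves $(H_\sigma-\zeta)v=(1+\zeta)G(u_0,x)\phi$. The lower bound for the form gives $\|v\|_\infty\lesssim T|G(u_0,x)|$.

(b) Let $Y=(H_\sigma+1)^{-1}$. The resolvent identity gives
\[
\partial_\sigma G=(1+(1+\zeta)G)\,(\partial_\sigma Y)\,(1+(1+\zeta)G).
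\]
By the Feynman--Kac formula, $Y(u,v)=\int_{[0,\infty)}\exp(-e^{2\sigma}t)\,d\pi_{u,v}(t)$, where $\pi_{u,v}$ is a positive measure of mass $e^{-|u-v|}/2$. Take $b_j=\sup_{\sigma\in U_j}|\partial_\sigma Y|$, and note that $\sum_j\sup_{\sigma\in U_j}e^{2\sigma}t\exp(-e^{2\sigma}t)\lesssim1$.

(c) Let $1/T\leq\beta\leq1/R$. Suppose first that $R\geq2$. Then each point of $I_j$ lies in an interval $I\subseteq I_j$ of length $R/2$. If $(H_\sigma-\zeta)v=\alpha\delta_x$ on $I$, then by variation of constants $v$ differs from a combination of $e^{\pm iku}$ by $O(|\alpha|+T^{-100}\sup_I|v|)$. For such a combination, the supremum and the quadratic mean on $I$ are comparable, since $\Re k\simeq1$ and $R\Im k\lesssim1$. Therefore
\begin{equation}\label{eq:supmean}
\sup_I|v|^2\lesssim|\alpha|^2+R^{-1}\int_I|v|^2.
\end{equation}
In particular, for $u,x\in I_j$,
\[
|G(u,x)|^2\lesssim1+R^{-1}\|G(\cdot,x)\|_2^2=1+(R\beta)^{-1}\Im G(x,x).
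\]
If $R=1$, the same bound follows from $\En(G(\cdot,x))\lesssim|G(x,x)|+\|G(\cdot,x)\|_2^2$. Taking $u=x$ gives $|G(x,x)|\lesssim1/(R\beta)$. The choice $\beta=1/T$ proves the first assertion.

Finally, $\Im G(x,x)$ is the Poisson integral of a positive measure. Its mean at height $1/T$ over an interval of length $\simeq1/R$ is thus controlled by a value at height $1/R$, which is $O(1)$. So the mean of $a(x)^2$ is $O(T/R)$, and the second assertion follows.
\end{proof}

\subsection{Estimate outside the free region}
By Lemma \ref{lem:green}(b) and \eqref{eq:ct}, $\sum_j[F(x)]_j\lesssim T^3e^{-c|x|/(2T)}$. So the part of \eqref{eq:goal2} with $|x|>X$ is negligible.

If $|x|\leq X$ and $x\notin I_{j-M}$, then $e^{2j}\mu(x)\geq T^{100}$. Interpolating Lemma \ref{lem:green}(a) with \eqref{eq:cauchy} gives $[F(x)]_j\lesssim T^2(e^{2j}\mu(x))^{-1/8}$. The total contribution of these pairs $(x,j)$ is $O(1)$.

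To treat $Z_j$, let $\sigma\in U_j$ and write $G(0,0)=\int(E-\zeta)^{-1}d\nu(E)$, where $\nu$ is the spectral measure of $\delta_0$. We have $\int(1+E)^{-1}d\nu\leq1/2$. By Lemma \ref{lem:green}(c), each interval of length $1/T$ in $[1/16,3]$ has $\nu$-measure $O(1/R_j)$. The function $\tilde f(E)=\int f(\lambda)(E-\zeta)^{-1}d\lambda$ is $O((1+E)^{-1})$ on $[0,\infty)\setminus[1/16,3]$, and $\|\tilde f\|_2+T^{-1}\|\tilde f'\|_2\lesssim1$ by Plancherel's theorem. Sobolev's inequality on intervals of length $1/T$ gives
\[
\|F_\sigma\|_{H^1}^2\leq\int(1+E)|\tilde f|^2d\nu\lesssim T/R_j.
\]
Interpolating with \eqref{eq:cauchy} for large $N$, we find $[F]_j\lessapprox TR_j^{-1/2}$, where $F$ is regarded as an $H^1$-valued function of $\sigma$. This bounds $x\mapsto[F(x)]_j$ in both $L^2$ and $L^\infty$. Since $1+|I_j|\lessapprox R_j$,
\[
\int_{Z_j}[F(x)]_j\,dx\lessapprox T\,\frac{\min\{|Z_j|,|Z_j|^{1/2}\}}{(1+|I_j|)^{1/2}}\lesssim T\big((1+|I_{j-M}|)^{1/2}-(1+|I_j|)^{1/2}\big).
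\]
The sum over $j$ telescopes, and is $\lessapprox TMX^{1/2}\lessapprox T^{3/2}$.

\subsection{Estimate in the free region}
For each dyadic $R$, partition $[1/8,2]$ into $R$ equal intervals $J$. Let $w_R$ be the probability density obtained by averaging $|f|^2$ on each $J$. For $x\in I_j\cap[-X,X]$ set
\[
N_j(x)^2=\int[G(x,0)]_j^2\,w_{R_j}(\lambda)\,d\lambda,
\]
and put $N_j(x)=0$ for other $x$. We will show that, for each $x$,
\begin{equation}\label{eq:N}
\sum_jR_j^{1/2}N_j(x)\lessapprox T^{3/2}.
\end{equation}

Let us first see why this suffices. By symmetry, and because $X/T\lessapprox1$, we need only consider the points of $I_j\cap[0,X]$ in one interval $[x_0,x_0+T]$, with $x_0\geq0$ independent of $j$. At those points $[F(x)]_j\lesssim N_j(x)$, by the Cauchy--Schwarz inequality. So \eqref{eq:N} disposes of $x\leq x_0+1$. The remaining points form an interval $I$ of length $O(R_j)$, on which
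\[
G(x,0)=G(x_0,0)\frac{\sin k(x_0+1-x)}{\sin k}+G(x_0+1,0)\frac{\sin k(x-x_0)}{\sin k}+\mathrm{err}.
\]
Here $|\sin k|\simeq1$, and $\mathrm{err}$ is the integral over $[x_0,x]$ of $e^{2\sigma}VG(\cdot,0)$ against a bounded function independent of $\sigma$. Thus $[\mathrm{err}]_j\lesssim T^2e^{2j}\mu(x)$, and the sum of this over $\{j:x\in I_j\}$ is $O(T^{-98})$.

For the main terms, let $R=R_j$. For a smooth cutoff $\varphi$ adapted to $[-CR,CR]$ we have $|\int\varphi(t)e^{\pm i(k-\overline{k'})t}dt|\lesssim R(1+R|\lambda-\lambda'|)^{-2}$, where $k'$ corresponds to $\lambda'$. Schur's test then gives, for any function $\alpha(\lambda)$,
\[
\int_I\Big|\int f\alpha\,e^{\pm ik(x-x_0)}d\lambda\Big|^2dx\lesssim R\sum_J\Big(\int_J|f\alpha|\Big)^2\lesssim\int|\alpha|^2w_R.
\]
Apply this to the increments in $\sigma$ of the coefficients of $e^{\pm ik(x-x_0)}$. The main terms contribute $O(R_j^{1/2}(N_j(x_0)+N_j(x_0+1)))$ to $\int_I[F(x)]_j\,dx$. So \eqref{eq:N} implies \eqref{eq:goal2}.

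To prove \eqref{eq:N}, fix $x\in[-X,X]$ and one of the $O(\log T)$ values of $R$. We consider only those $j$ with $R_j=R$ and $x\in I_j$; for them $|I_j|\lessapprox R$.

\emph{Scales with $|Z_j|\leq1$.} All the corresponding intervals $I_{j-M}$ lie in one interval $I^*$ of length $\lessapprox R$. Off the interior of $I_{j-M}$ we have $|G(\cdot,x)|\lesssim T^{-40}$, by Lemma \ref{lem:green}(a) and \eqref{eq:ct}. On each component of $Z_j$, the function $v=|G(\cdot,x)|$ satisfies $v''\geq-2v$ by Kato's inequality. The component has length at most $1$, so the maximum of $v$ is at most $4/3$ times the larger endpoint value. With Lemma \ref{lem:green}(c) and \eqref{eq:ct}, this gives
\[
|G(u,x)|\lesssim a(x)\big(\chr_{I^*}(u)+T^{-1}e^{-c|u-x|/(2T)}\big)\qquad(u\in\RR),
\]
and likewise with $0$ in place of $x$. The function in brackets is bounded, is independent of $j$, and has integral $\lessapprox R$. By Lemma \ref{lem:green}(b), $|\partial_\sigma G(x,0)|\lesssim a(x)a(0)\ell_j$ on $U_j$, where the numbers $\ell_j$ do not depend on $\lambda$ and $\sum_j\ell_j\lessapprox R$. Lemma \ref{lem:green}(c) now gives $N_j(x)\lesssim(T/R)^{3/2}\ell_j$. These scales therefore contribute $\lessapprox T^{3/2}$ to \eqref{eq:N}.

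\emph{Scales with $|Z_j|>1$.} Here $|I_{j-M}|>|I_j|+1$. Counting in each residue class modulo $M$, we see that there are $\lessapprox R$ such scales. If $R=1$, it is enough to note that $[G(x,0)]_j\lessapprox T^{3/2}$ by \eqref{eq:cauchy}.

Let $R\geq2$, and let $\tilde G$ be the Green function of $H_\sigma$ on $[-2X,2X]$ with Dirichlet conditions. It satisfies \eqref{eq:ct}, \eqref{eq:cauchy} and Lemma \ref{lem:green}(c), with the same proofs. Cutting off $G(\cdot,0)$ near $\pm2X$ and using \eqref{eq:ct}, we see that $(G-\tilde G)(x,0)$ is negligible for $|\Im\sigma|\leq c/T$. The same is then true of its $\sigma$-derivative, so we may replace $G$ by $\tilde G$.

Let $E_n(\sigma)$ and $\phi_n$ be the Dirichlet eigenvalues and normalised real eigenfunctions. Then $E_n'=2e^{2\sigma}\int V\phi_n^2\geq0$, and
\[
|\partial_\sigma\tilde G(x,0)|\leq\int e^{2\sigma}V(u)\big(|\tilde G(u,x)|^2+|\tilde G(u,0)|^2\big)du.
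\]
The points $u\in I_j$ contribute $O(T^{-98})$. For $u\notin I_j$ we apply \eqref{eq:supmean}, with $\alpha=0$, to $\tilde G(u,\cdot)$, whose squared $L^2$ norm is $\sum_n\phi_n(u)^2|E_n-\zeta|^{-2}$. Thus, on $U_j$,
\[
|\partial_\sigma\tilde G(x,0)|\lesssim T^{-98}+\frac1R\sum_n\frac{E_n'(\sigma)}{|E_n(\sigma)-\zeta|^2}.
\]
Since $E_n\geq(\pi n/(4X))^2$, the integral of the last sum over $\sigma\in\RR$ is $O(XT)$. So the variations of $\tilde G(x,0)$ on the intervals $U_j$ in question add up to $\lessapprox T^2/R$.

For any $\phi\in C^1(U_j)$, splitting the integral that defines $[\phi]_j$ at $|\sigma-\sigma'|=T^{-20}$ gives
\[
[\phi]_j^2\lessapprox\|\phi\|_\infty\|\phi'\|_1+T^{-10}\|\phi'\|_\infty^2.
\]
We have $|\tilde G(x,0)|\lesssim T/R$ and $|\partial_\sigma\tilde G(x,0)|\lesssim T^2$. It follows that $\sum_jN_j(x)^2\lessapprox T^3/R^2$. There are $\lessapprox R$ terms, so the Cauchy--Schwarz inequality gives $\sum_jR^{1/2}N_j(x)\lessapprox T^{3/2}$. This proves \eqref{eq:N}, and with it Proposition \ref{prp:res}. \qed

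\section{Two counterexamples}\label{s:ex}

Suppose that the Bochner--Riesz means of order $\delta\geq0$ are uniformly bounded on $L^p(\RR^2)$. For $\Im\zeta>0$ and $E\geq0$,
\[
(E-\zeta)^{-1}=(\delta+1)\int_0^\infty(1-E/r)_+^\delta\,r^\delta(r-\zeta)^{-2-\delta}dr.
\]
Consequently, for $U$ in the domain of $\opL$, $\Re\zeta\simeq1$ and small $\Im\zeta>0$,
\begin{equation}\label{eq:nec}
\|U\|_p\lesssim(\Im\zeta)^{-1-\delta}\|(\opL-\zeta)U\|_p.
\end{equation}

\subsection{A nondoubling single-well potential}
Let $V(x)=\sinh^2x$, and suppose that \ref{en:l1} holds for some $s<3/2$. Then \eqref{eq:nec} holds with $p=1$ and some $\delta<1$. Translating $x$ and dilating $y$, we may replace $V$ by $4e^{-2a}V(x+a)$ without changing the constant. Letting $a\to\infty$, we obtain \eqref{eq:nec} for $\opL_0=-\partial_x^2-e^{2x}\partial_y^2$ and $U\in C_c^\infty$.

Let $c=\cosh x+e^{-x}y^2/2$. Direct differentiation gives
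\[
\opL_0\big(e^{-x/2}\phi(c)\big)=-e^{-x/2}\big((c^2-1)\phi''(c)+2c\phi'(c)+\phi(c)/4\big).
\]
Take $k=1+i\beta$ with $\beta>0$ small, $\nu=-1/2+ik$ and $U=e^{-x/2}c^\nu$. Then $(\opL_0-k^2)U=\nu(\nu-1)c^{-2}U$. For $b>0$,
\[
\iint e^{-x/2}c^{-1/2-b}\,dx\,dy=\sqrt2\int_\RR(\cosh x)^{-b}dx\int_\RR(1+t^2)^{-1/2-b}dt.
\]
Hence $\|U\|_1\simeq\beta^{-2}$, while $\|(\opL_0-k^2)U\|_1\simeq1$. Apply \eqref{eq:nec} to $\psi(c/R)U$ and let $R\to\infty$; the error terms are $O(|U|\chr_{\{c\geq R\}})$. We get $\beta^{-2}\lesssim\beta^{-1-\delta}$, a contradiction. This completes the proof of Theorem \ref{thm:plane}.

\subsection{A bounded potential with narrow resonances}\label{ss:res}
By duality we may take $1\leq p<2$. For integers $b\geq1$ let
\[
W_b=2\cdot\chr_{\{\pi/4<|x|<b\}},\qquad\beta=e^{-2b},\qquad k=\sqrt{1+i\beta}.
\]
Let $u\in C^1([0,\infty))$ equal $e^{ik(x-b)}$ for $x\geq b$ and solve $-u''+W_bu=u$ on $[0,b]$. On $[\pi/4,b]$,
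\[
u(x)=\tfrac12(1-ik)e^{b-x}+\tfrac12(1+ik)e^{x-b}.
\]
The first summand continues to $[0,\pi/4]$ as a multiple of $\cos x$, so $|u'(0)|\lesssim e^{-b}$. Thus $v(x)=u(|x|)-u'(0)|x|\psi(4|x|)$ belongs to $H^2(\RR)$, and
\[
\|(\opH[W_b]-k^2)v\|_p\lesssim\beta e^b+e^{-b}\simeq\beta^{1/2},\qquad\|v\|_p\gtrsim\beta^{-1/p}.
\]
Now set $V=1+\sum_bW_b(\cdot-e^{3b})$, so that $1\leq V\leq3$. The bumps other than the $b$th are at distance $\gtrsim e^{3b}$ from $e^{3b}$. Hence the $L^p$ norm of $v(\cdot-e^{3b})$ on their union is $O(\exp(-c_0e^b))$ for some $c_0>0$. Apply \eqref{eq:nec} with $\zeta=1+k^2$ and $U=v(x-e^{3b})e^{iy}\psi(|y|/R)$, and let $R\to\infty$. We obtain $\beta^{-1/p}\lesssim\beta^{-1/2-\delta}$ for all large $b$, that is, $\delta\geq1/p-1/2$. This completes the proof of Corollary \ref{cor:br}.

\end{document}
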